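\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Nl}{\mathcal{N}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Cm}{\mathcal{C}_{-}}
\newcommand{\y}{\langle y\rangle}
\newtheorem{thm}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\title{Morse scalar curvatures: blow-up without energy bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize
\begin{abstract}
\noindent We classify the blow-ups of the prescribed scalar curvature equation and of its subcritical approximation, for a Morse function on a closed manifold of dimension $n\geq5$. Nothing is assumed on the energy or on the weak limit. Either each blow-up point carries exactly one bubble, or $n\geq7$ and the limit is a singular solution containing an infinite tower of bubbles. In particular a Morse index bound implies an energy bound and isolated simple blow-up, as Malchiodi and Mayer expected. For every $n\geq7$ we show that towers occur for explicit Morse functions on the sphere.

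\medskip
\noindent{\it Key Words:} Prescribed scalar curvature, a priori estimates, Morse index, bubble towers.
\end{abstract}
}

\tableofcontents

\section{Introduction}

Let $(M^n,g_0)$ be a closed connected manifold of positive Yamabe invariant, and let $K$ be a smooth positive function on $M$. The metric $u^{\frac4{n-2}}g_0$ has scalar curvature $K$ exactly when
\begin{equation}\label{eq:crit}
L_{g_0}u:=-c_n\Delta u+R_{g_0}u=Ku^{\frac{n+2}{n-2}},\qquad u>0,\qquad c_n=\tfrac{4(n-1)}{n-2}.
\end{equation}
On the sphere this equation is not always solvable \cite{kw}. Existence criteria were obtained by Bahri and Coron \cite{bc}, Chang, Gursky and Yang \cite{cgy}, Schoen and Zhang \cite{sz} and Li \cite{li}, among others. Several of them rest on a description of all solutions of
\begin{equation}\label{eq:sub}
L_{g_0}u=Ku^{p},\qquad u>0,\qquad p=\tfrac{n+2}{n-2}-\tau,
\end{equation}
as $0\leq\tau\to0$, for a Morse function $K$ satisfying
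\begin{equation}\label{eq:nd}
\Delta K\neq0\quad\text{at every critical point of }K.
\end{equation}
On $S^3$ and $S^4$ every blow-up point carries one bubble, and the energy $\int Ku^{p+1}$ is bounded as a consequence.

For $n\geq5$ the picture is less complete. Chen and Lin \cite{cl1,cl2,cl4} used moving planes to study the critical equation in the conformally flat case, and in \cite{cl3} they found blow-up with infinite energy for $n\geq7$. On general manifolds, Malchiodi and Mayer \cite[Theorem 1]{mm1} proved that solutions of \eqref{eq:sub} with \emph{bounded energy} and \emph{zero weak limit} have only isolated simple blow-ups, that is, one bubble at each blow-up point. These points belong to
\[
\Cm=\{\nabla K=0\}\cap\{\Delta K<0\},
\]
and the corresponding solutions are constructed in \cite{mm2}. In \cite[Remark 1.2(d)]{mm1} the authors state the expectation that a Morse index bound can replace the energy bound, and they ask about non-zero weak limits. Ahmedou, Ben Ayed and El Mehdi \cite{abe1} treated non-zero weak limits on $S^n$ for $n\geq7$, still with bounded energy.

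Here we remove both hypotheses, on every manifold and for every $n\geq5$. The first step is an estimate that needs no non-degeneracy of $K$.

\begin{thm}\label{t:bound}
Let $n\geq5$ and let $K$ be smooth and positive. There are $\tau_0,C>0$ such that every solution of \eqref{eq:sub} with $0\leq\tau\leq\tau_0$ satisfies
\[
\big(\tau+|\nabla K|^2\big)\,u^{p-1}\leq C\quad\text{on }M.
\]
Moreover these solutions are uniformly bounded on compact subsets of $\{\Delta K>0\}$.
\end{thm}

To state the main result, set
\[
\delta_{a,\mu}=\Big(\frac{4n(n-1)}{K(a)}\Big)^{\frac{n-2}4}\Big(\frac{\mu}{\mu^2+d_{g_0}(a,\cdot)^2}\Big)^{\frac{n-2}2},\quad
\Lambda=-\frac{2}{(n-2)^2}\frac{\Delta K}{K},\quad
\gamma_n=\frac{4\,\Gamma(n)}{(n-2)\Gamma(\frac n2)^2}.
\]
We write $f\simeq g$ if $f/g$ lies between two positive constants. The \emph{Morse index} of $u$ is the index of the form $\phi\mapsto\int(\phi L_{g_0}\phi-pKu^{p-1}\phi^2)$. It differs by one from the index for the scaling-invariant functional of \cite{mm1}.

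\begin{thm}\label{t:main}
Let $n\geq5$ and let $K$ be a positive Morse function satisfying \eqref{eq:nd}. Let $(u_m)$ be any sequence of solutions of \eqref{eq:sub} with $0\leq\tau_m\to0$. Along a subsequence, $u_m\to u_\infty$ in $C^2_{loc}(M\setminus\Cm)$ and exactly one of the following holds.
\begin{enumerate}[label=(\Alph*)]
\item The limit $u_\infty$ is zero or a smooth solution of \eqref{eq:crit} on $M$. There are $q\geq0$ distinct points $x_j\in\Cm$ and scales $\mu_{j,m}\to0$ such that
\[
\Big\|u_m-u_\infty-\sum_{j=1}^q\delta_{x_j,\mu_{j,m}}\Big\|_{W^{1,2}}\to0,\qquad
u_m\simeq u_\infty+\sum_{j=1}^q\delta_{x_j,\mu_{j,m}}\ \text{ on }M,
\]
and
\begin{equation}\label{eq:rate}
\frac{\tau_m}{\mu_{j,m}^2}\longrightarrow
\begin{cases}\Lambda(x_j)&\text{if }n\neq6,\\ \Lambda(x_j)-\frac14K(x_j)u_\infty(x_j)&\text{if }n=6.\end{cases}
\end{equation}
If $n=5$ and $q\geq1$, then $u_\infty\equiv0$.
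\item We have $n\geq7$, and $u_\infty$ is positive and singular at some $x_0\in\Cm$. There are $\nu_j\searrow0$ such that
\[
u_\infty\simeq\sum_{j=1}^\infty\delta_{x_0,\nu_j}\ \text{ near }x_0,\qquad
\frac{\nu_{j+1}^{\,n-6}}{\nu_j^{\,n-2}}\longrightarrow\Big(\frac{\Lambda(x_0)}{\gamma_n}\Big)^2.
\]
The energy and the Morse index of $u_m$ tend to infinity, and $\inf_m\min_Mu_m>0$.
\end{enumerate}
\end{thm}

\begin{corollary}\label{c:main}
In Theorem \ref{t:main} the energy is bounded and only (A) occurs, as soon as one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item $n=5$ or $n=6$;
\item the Morse index of $u_m$ is bounded;
\item $\min_Mu_m\to0$;
\item the energy of $u_m$ is bounded.
\end{enumerate}
If in addition $\tau_m=0$ and $n\neq6$, then $(u_m)$ is bounded in $C^2(M)$.
\end{corollary}

Theorem 1 of \cite{mm1} is the case in which (iii) and (iv) both hold. The next result shows that alternative (B) cannot be dropped in any dimension $n\geq7$.

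\begin{thm}\label{t:ex}
Let $n\geq7$. There is $\varepsilon_0(n)>0$ with the following property. Let $0<\varepsilon\leq\varepsilon_0$ and $a_1,\dots,a_n\in[0,1)$, and put
\[
K(\xi)=1+\varepsilon\Big(\xi_{n+1}^2+\sum_{i=1}^na_i\xi_i^2\Big),\qquad\xi\in S^n\subset\R^{n+1}.
\]
For each $E>0$ there is $\tau_E>0$ such that \eqref{eq:sub} has a solution of energy at least $E$ for every $\tau\in[0,\tau_E]$. In particular \eqref{eq:crit} has infinitely many solutions.
\end{thm}

This $K$ is Morse and satisfies \eqref{eq:nd} if the numbers $a_1,\dots,a_n,1$ are distinct and none of them equals their mean.

\begin{remark}
The relation with earlier work is as follows.
\begin{enumerate}[label=(\alph*)]
\item For $\tau=0$ and a flat metric, the bound $u\leq C|x|^{\frac{2-n}2}$ near a critical point of $K$, the threshold between $n\leq6$ and $n\geq7$, and the appearance of singular limits go back to Chen and Lin \cite{cl1,cl2,cl3}. The finiteness of the energy on $S^5$ and $S^6$ is credited to them in \cite{abe1}. Our proof of Theorem \ref{t:bound} uses no reflection, so it applies to all metrics and to $\tau>0$.
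\item On $S^n$ with $n\geq7$, bounded energy and $u_\infty\not\equiv0$, the decomposition and the rate in (A) are in \cite[Theorem 1.1]{abe1}. For $n=6$, \eqref{eq:rate} gives the necessary condition $-\Delta K\geq2K^2u_\infty$ at each blow-up point. We do not study its sufficiency.
\item Infinitely many solutions are known for certain rotationally symmetric functions \cite{cl3,wy}. For Morse functions, \cite{abe2} gives any prescribed finite number of solutions, with a closeness of $K$ to a constant that depends on this number. In Theorem \ref{t:ex} the Morse function is fixed, but it has reflection symmetries.
\item Testing the equation with the derivatives of a bubble is the method of Bahri \cite{ba} and of \cite{mm1}. The use of spherical means and Pohozaev identities in Section \ref{s:local} follows Schoen, Li \cite{li} and Druet \cite{dr}. The translational identity and singular limits also appear in \cite{mm3}.
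\end{enumerate}
\end{remark}

We describe the idea of the proof. Without an energy bound, $u_m$ cannot be written as a finite sum of bubbles plus a small error. We therefore look at \emph{one} bubble $U$ and write $u=U+v$ on all of $M$, although $v$ may be very large away from the centre. By convexity, the remainder $u^p-U^p-pU^{p-1}v$ is non-negative. The dilation mode of $U$ has a sign outside the core of the bubble. Testing with this mode bounds the integral of the remainder against $U$ by $C\mu^2$, where $\mu$ is the scale of $U$. This one number controls the effect of all other bubbles, however many there are. The translation modes then give $|\nabla K|=o(\mu)$ at the centre, which is the key to Theorem \ref{t:bound}.

After that, only concentric towers remain. In a tower, a bubble of scale $\mu$ that is not the highest can be balanced only by another one of scale about $\mu^{\frac{n-6}{n-2}}$. For $n\geq7$ this scale is still small, so the tower has no lowest bubble.

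Section \ref{s:prel} contains the preliminaries. Section \ref{s:one} studies one bubble and proves Theorem \ref{t:bound}. Section \ref{s:local} analyses blow-up at a point of $\Cm$, and Section \ref{s:class} deduces Theorem \ref{t:main}. Theorem \ref{t:ex} is proved in Section \ref{s:ex}. Three technical lemmas are proved in the appendix.

\section{Setting and preliminaries}\label{s:prel}

\noindent{\bf Notation.} We often omit the index $m$, and we pass to subsequences freely. Let
\[
N=\tfrac{n-2}2,\quad p_0=\tfrac{n+2}{n-2},\quad A=n(n-2),\quad P_g=c_n^{-1}L_g,\quad \y=(1+|y|^2)^{\frac12}.
\]
The function $U=\y^{2-n}$ solves $-\Delta U=AU^{p_0}$. Put $U_\mu=\mu^{-N}U(\cdot/\mu)$ and $V=p_0AU^{p_0-1}=n(n+2)\y^{-4}$. The functions
\[
Z_0=NU+y\cdot\nabla U=N\tfrac{1-|y|^2}{1+|y|^2}U,\qquad Z_i=\partial_iU\quad(1\leq i\leq n)
\]
solve $-\Delta Z=VZ$. With $I=\int_{\R^n}U^{p_0+1}$ we have
\begin{equation}\label{eq:const}
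\beta:=\frac{AI}{p_0+1}=2N^2I,\qquad\int_{\R^n}|y|^2U^{p_0+1}=\frac{n}{n-2}I,\qquad\gamma_n=\frac{|S^{n-1}|}{NI}.
\end{equation}

For $a\in M$ choose $g_a=u_a^{\frac4{n-2}}g_0$ with $u_a(a)=1$, $\nabla u_a(a)=0$ and $\mathrm{Ric}_{g_a}(a)=0$. This is the first step in the construction of conformal normal coordinates \cite{lp}. We take for $\log u_a$ a cut-off quadratic polynomial, so all bounds are uniform in $a$. In $g_a$-normal coordinates on a ball $B_{2\rho_0}$,
\begin{equation}\label{eq:metric}
g_a^{ij}=\delta^{ij}+h^{ij}(x)+O(|x|^3),\qquad\sqrt{\det g_a}=1+O(|x|^3),\qquad R_{g_a}=O(|x|).
\end{equation}
Here $h^{ij}$ is quadratic and trace-free with $h^{ij}x_j=0$, and the expansions can be differentiated. If $u$ solves \eqref{eq:sub}, conformal covariance gives
\begin{equation}\label{eq:cov}
L_{g_a}(u/u_a)=Ku_a^{-\tau}(u/u_a)^p.
\end{equation}

\medskip
\noindent{\bf Pohozaev identities.} In coordinates, the equation $P_gu=A\kappa u^p$ reads
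\[
-\partial_i(\mathsf a^{ij}u_j)+\mathsf cu=A\mathsf ku^p,\qquad(\mathsf a^{ij},\mathsf c,\mathsf k)=\sqrt{\det g}\,(g^{ij},c_n^{-1}R_g,\kappa).
\]
Put $S^i_l=\mathsf a^{ij}u_ju_l-\delta^i_l\big(\frac12\mathsf a^{jk}u_ju_k+\frac12\mathsf cu^2-\frac A{p+1}\mathsf ku^{p+1}\big)$ and
\[
T_l(r)=\int_{\partial B_r}S^i_l\,\frac{x_i}r,\qquad H(r)=\int_{\partial B_r}\big(x^lS^i_l+Nu\,\mathsf a^{ij}u_j\big)\frac{x_i}r .
\]
For a solution in $B_r$ the divergence theorem gives
\begin{align}
T_l(r)&=\int_{B_r}\tfrac A{p+1}\partial_l\mathsf k\,u^{p+1}-\tfrac12\partial_l\mathsf a^{ij}u_iu_j-\tfrac12\partial_l\mathsf c\,u^2,\label{eq:T}\\
H(r)&=\int_{B_r}\tfrac A{p+1}(N\tau\mathsf k+x\cdot\nabla\mathsf k)u^{p+1}-\tfrac12(x\cdot\nabla\mathsf a^{ij})u_iu_j-(\mathsf c+\tfrac12x\cdot\nabla\mathsf c)u^2.\label{eq:H}
\end{align}
In the flat case with $\tau=0$, a radial function $u=r^{-N}f$ has
\begin{equation}\label{eq:Hrad}
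H=|S^{n-1}|\big(\tfrac12f'^2-\tfrac12N^2f^2+2N^2\kappa f^{p_0+1}\big),\qquad{}'=r\partial_r .
\end{equation}

We use the following results of Caffarelli, Gidas and Spruck \cite[Section 8]{cgs}. A positive solution of $-\Delta u=Au^{p_0}$ in $\R^n$ has the form $U_\mu(\cdot-b)$. A positive solution in $\R^n\setminus\{0\}$ with a non-removable singularity is radial. By \eqref{eq:Hrad}, a radial solution with $H=0$ has $f=(2\cosh\log\frac r\mu)^{-N}$, so it equals $U_\mu$. Hence:

\begin{lemma}\label{l:cgs}
A positive solution of $-\Delta u=Au^{p_0}$ in $\R^n\setminus\{0\}$ with $H=0$ has the form $U_\mu(\cdot-b)$.
\end{lemma}

The next lemma is a version of the standard non-degeneracy of $U$.

\begin{lemma}\label{l:ker}
Let $-\Delta\psi=V\psi$ in $\R^n$, with $\psi(0)=0$, $\nabla\psi(0)=0$ and $\int\y^{-n-1}|\psi|<\infty$. Then $\psi=0$.
\end{lemma}

\noindent{\bf Projected bubbles.} Fix $a\in M$ and a small $\mu>0$, and let $\hat g=\mu^{-2}g_a$. Denote by $y$ the $\hat g$-normal coordinates at $a$, and by $|y|$ the $\hat g$-distance from $a$ on all of $M$. Then $\mu\y\leq C$, and the radial functions $U,V,Z_0$ are defined on $M$. Let $\chi$ be a radial cut-off at scale $1/\mu$, equal to $1$ for $\mu|y|\leq\rho_0$ and to $0$ for $\mu|y|\geq2\rho_0$. On $M$ we let $Z_i$ stand for $\chi\partial_iU$. With $\G=P_{\hat g}^{-1}$, put
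\[
\hat U=\G(AU^{p_0}),\qquad\hat Z_j=\G(VZ_j)\quad(0\leq j\leq n).
\]

\begin{lemma}\label{l:proj}
Uniformly in $a$ and small $\mu$, the following hold on $M$.
\begin{enumerate}[label=(\roman*)]
\item $\int\y^{-n-1}|\G\phi|\leq C\int U|\phi|$ for every bounded $\phi$, with integrals taken with respect to $\hat g$.
\item $|\hat U-U|+|\hat Z_0-Z_0|\leq C(\mu\y)^{5/2}U$, and $|\hat Z_i-Z_i|\leq C\mu U$ for $i\geq1$.
\item $\hat Z_0\leq-cU$ on $\{|y|\geq2\}$, for some $c>0$.
\end{enumerate}
\end{lemma}

In particular
\begin{equation}\label{eq:Zb}
|\hat Z_0|\leq CU,\qquad|\hat Z_i|\leq C\y^{-1}U\ \ (i\geq1),\qquad|\hat Z_j-Z_j|\leq C\mu\y U\ \ (j\geq0).
\end{equation}

\section{One bubble and its $v$-part}\label{s:one}

In this section $K$ is any smooth positive function, and $u=u_m$ solves \eqref{eq:sub} with $\tau=\tau_m\to0$. For $a\in M$ define $\mu=\mu(a)$ by
\[
\mu^{-2}=\frac{K(a)}{4n(n-1)}u(a)^{p-1}.
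\]
By \eqref{eq:cov}, the function $\hat u=u/(u(a)u_a)$ satisfies
\begin{equation}\label{eq:hat}
P_{\hat g}\hat u=A\kappa\hat u^p\ \text{ on }M,\qquad\kappa=Ku_a^{-\tau}/K(a).
\end{equation}

\begin{definition}
A sequence $a=a_m$ of critical points of $u_m$ is a \emph{peak} if $\mu(a)\to0$ and $\hat u\to U$ in $C^2_{loc}(\R^n)$ in the coordinates $y$.
\end{definition}

Peaks are found in the usual way. Suppose that $b=b_m$ satisfies
\begin{equation}\label{eq:sel}
\mu(b)\to0,\qquad u\leq(1+o(1))u(b)\ \text{ on }B_{R\mu(b)}(b)\ \text{ for every }R.
\end{equation}
By elliptic estimates and \cite{cgs}, the rescaling at $b$ converges to $U$. Since the maximum of $U$ is non-degenerate, there is a peak $a$ with $d(a,b)=o(\mu(b))$ and $\mu(a)/\mu(b)\to1$.

\begin{proposition}\label{p:key}
Every peak satisfies
\[
|\nabla K(a)|=o(\mu)\qquad\text{and}\qquad\tau\leq(\Lambda(a)+o(1))\mu^2.
\]
\end{proposition}

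\begin{proof}
Integrals are over $(M,\hat g)$ unless indicated otherwise. Put
\[
v=\hat u-U,\qquad\Nl=A\kappa\big(\hat u^p-U^p-pU^{p-1}v\big),\qquad Q=\int U\Nl,
\]
\[
\sigma=\tau+\mu|\nabla K(a)|+\mu^2,\qquad\|v\|_*=\int\y^{-n-1}|v|.
\]
By convexity $\Nl\geq0$ on $M$. Moreover $v(0)=0$, $\nabla v(0)=0$ and $\sigma\to0$. Equation \eqref{eq:hat} becomes
\begin{equation}\label{eq:dec}
P_{\hat g}\hat u=AU^{p_0}+Vv+E+F+\Nl,
\end{equation}
where $E=AU^{p_0}(\kappa U^{-\tau}-1)$ and $F=AU^{p_0-1}(p\kappa U^{-\tau}-p_0)v$.

The function $\kappa$ is bounded, $|\kappa-1|\leq C\sigma\y^2$, and $|U^{-\tau}-1|\leq C\tau\y^{1/2}$. Hence
\[
|\kappa U^{-\tau}-1|+|p\kappa U^{-\tau}-p_0|\leq C\min\{\sigma\y^2,\y^{1/2}\}\leq C\sigma^{1/3}\y,
\]
and therefore
\begin{equation}\label{eq:EF}
|E|\leq C\sigma\y^{-n},\qquad\int U|E|\leq C\sigma,\qquad\int U|F|\leq C\sigma^{1/3}\|v\|_* .
\end{equation}

\smallskip
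\noindent\emph{Step 1. We claim that, for every fixed $R$,}
\begin{equation}\label{eq:step1}
\|v\|_*\leq C(Q+\sigma),\qquad\int_{B_R}\Nl=o(Q+\sigma).
\end{equation}
By \eqref{eq:dec}, $v=(\hat U-U)+\G(Vv+E+F+\Nl)$. Lemma \ref{l:proj} and \eqref{eq:EF} give
\[
\|v\|_*\leq C\Big(\mu^{5/2}+\int\y^{-n-2}|v|+\sigma+\sigma^{1/3}\|v\|_*+Q\Big).
\]
The part of the integral outside $B_{R_0}$ is at most $\|v\|_*/R_0$. So, for a large fixed $R_0$,
\begin{equation}\label{eq:loc1}
\|v\|_*\leq C\Big(\int_{B_{R_0}}|v|+Q+\sigma\Big).
\end{equation}
On a fixed ball we have $\hat u\to U$, hence $P_{\hat g}v=(V+o(1))v+O(\sigma)$. Interior estimates yield
\begin{equation}\label{eq:loc2}
\|v\|_{C^{1,1/2}(B_R)}\leq C_R(\|v\|_*+\sigma).
\end{equation}
Suppose that $(Q+\sigma)/\|v\|_*\to0$ along a subsequence. Then $v/\|v\|_*$ converges in $C^1_{loc}$ to a function $\psi$ as in Lemma \ref{l:ker}, the integral bound coming from Fatou's lemma. So $\psi=0$, which contradicts \eqref{eq:loc1}. This proves the first claim. On $B_R$ we have $\Nl\leq C_Rv^2$ and $v\to0$ uniformly, so the second claim follows from \eqref{eq:loc2}.

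\smallskip
\noindent\emph{Step 2. Testing.} Since $\G$ is symmetric,
\[
\int\hat Z_jP_{\hat g}\hat u=\int VZ_j\hat u,\qquad\int\hat Z_jAU^{p_0}=\int VZ_j\hat U .
\]
Multiplying \eqref{eq:dec} by $\hat Z_j$ we therefore obtain
\[
\int\hat Z_j(E+\Nl)=\int VZ_j(U-\hat U)+\int Vv(Z_j-\hat Z_j)-\int\hat Z_jF.
\]
By Lemma \ref{l:proj}(ii), \eqref{eq:Zb} and \eqref{eq:EF}, the terms on the right are $O(\mu^{5/2})$, $O(\mu\|v\|_*)$ and $O(\sigma^{1/3}\|v\|_*)$. By Step 1,
\begin{equation}\label{eq:test}
\int\hat Z_j\Nl+\int\hat Z_jE=o(Q+\sigma),\qquad0\leq j\leq n.
\end{equation}
Locally uniformly we have $\kappa U^{-\tau}-1=\phi+o(\sigma)$, where
\[
\phi(y)=-\tau\log U+\mu\frac{\nabla K(a)\cdot y}{K(a)}+\frac{\mu^2}2\frac{\nabla^2K(a)(y,y)}{K(a)}.
\]
Since $|\hat Z_jE|\leq C\sigma\y^{2-2n}$, it follows that $\int\hat Z_jE=A\int_{\R^n}Z_jU^{p_0}\phi+o(\sigma)$. Now
\[
(p_0+1)Z_0U^{p_0}=\mathrm{div}(yU^{p_0+1}),\qquad(p_0+1)Z_iU^{p_0}=\partial_iU^{p_0+1}.
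\]
Integrating by parts and using \eqref{eq:const}, we find
\begin{equation}\label{eq:ZE}
\int\hat Z_0E=-\beta N\big(\tau-\Lambda(a)\mu^2\big)+o(\sigma),\qquad\int\hat Z_iE=-\beta\mu\frac{\partial_iK(a)}{K(a)}+o(\sigma).
\end{equation}

\smallskip
\noindent\emph{Step 3. Conclusion.} By Lemma \ref{l:proj}(iii), \eqref{eq:step1} and $\Nl\geq0$,
\[
-\int\hat Z_0\Nl\geq cQ-o(Q+\sigma).
\]
For $i\geq1$, \eqref{eq:Zb} and \eqref{eq:step1} give $|\int\hat Z_i\Nl|\leq CQ/R+o(Q+\sigma)$ for every $R$. So this integral is $o(Q+\sigma)$. Inserting these facts and \eqref{eq:ZE} in \eqref{eq:test}, we get for some $c'>0$
\[
c'Q+\tau+\mu|\nabla K(a)|\leq\Lambda(a)\mu^2+o(Q+\sigma),\qquad\mu|\nabla K(a)|=o(Q+\sigma).
\]
The first inequality gives $Q+\sigma\leq C\mu^2$. Hence $o(Q+\sigma)=o(\mu^2)$, and both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bound}]
Suppose the first assertion fails. Then there are solutions with $\tau_m\to0$ and $\max\zeta^2u^{p-1}\to\infty$, where $\zeta=(\tau+|\nabla K|^2)^{1/2}$. Let $b$ be a maximum point of $\zeta^2u^{p-1}$, so that $\zeta(b)/\mu(b)\to\infty$. The functions $\zeta$ are uniformly Lipschitz, so $\zeta\geq(1-o(1))\zeta(b)$ on $B_{R\mu(b)}(b)$. Thus \eqref{eq:sel} holds, and there is a peak $a$ with $d(a,b)=o(\mu)$. Proposition \ref{p:key} gives $\zeta(a)\leq C\mu$. Hence $\zeta(b)\leq C\mu(b)$, a contradiction.

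For the second assertion, let $B$ be a small ball with $\bar B\subset\{\Delta K>0\}$, and suppose a sequence of solutions is unbounded on a compact subset of $B$. By the first assertion $\tau_m\to0$. The same argument with $\zeta=d(\cdot,M\setminus B)$ produces a peak $a\in B$. Then $0\leq\tau\leq(\Lambda(a)+o(1))\mu^2<0$, which is absurd.
\end{proof}

\section{Blow-up analysis at a critical point}\label{s:local}

This section is local. Let $g$ be a metric on $B_{2\rho_0}\subset\R^n$ of the form \eqref{eq:metric}. Let $\kappa_m$ be bounded in $C^3$ and bounded below by a positive constant, with
\[
\kappa_m(0)=1,\quad\nabla\kappa_m(0)=0,\quad\nabla^2\kappa_m(0)\to\Hs,\quad\det\Hs\neq0,\quad\Lambda:=-\tfrac{2\,\mathrm{tr}\,\Hs}{(n-2)^2}>0.
\]
We consider positive functions $u=u_m$ on $B_{2\rho_0}$ such that, with $0\leq\tau_m\to0$,
\begin{equation}\label{eq:hyp}
P_gu=A\kappa_mu^p,\qquad(\tau+|x|^2)u^{p-1}\leq C,\qquad\sup u\to\infty .
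\end{equation}
We may assume that $u_m\to u_\infty$ in $C^2_{loc}$ away from the origin. Put $\mu_*=(\sup u)^{-\frac{p-1}2}$, and let $\bar u(r)$ be the mean of $u$ on $\partial B_r$.

\begin{proposition}\label{p:local}
There is $\rho>0$ such that, along a subsequence, one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item The singularity of $u_\infty$ at $0$ is removable. With $\ell_m=\bar u_m(\rho)$,
\[
u_m\simeq U_{\mu_*}+\ell_m\ \text{ in }B_\rho,\qquad\|u_m-u_\infty-U_{\mu_*}\|_{W^{1,2}(B_\rho)}\to0.
\]
Moreover there are numbers $e_m\simeq\ell_m$ with $e_m\to u_\infty(0)$ and
\begin{equation}\label{eq:single}
\tau+\gamma_ne_m\mu_*^N=(\Lambda+o(1))\mu_*^2 .
\end{equation}
\item We have $n\geq7$, and there are $\nu_j\searrow0$ such that $\nu_j^Nu_\infty(\nu_j\,\cdot)\to U$ in $C^2_{loc}(\R^n\setminus\{0\})$. Moreover $u_\infty\simeq\sum_jU_{\nu_j}$ near $0$, and
\[
\gamma_n(\nu_{j+1}/\nu_j)^N=(\Lambda+o(1))\nu_{j+1}^2 .
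\]
\end{enumerate}
\end{proposition}

We begin with some consequences of \eqref{eq:hyp}. First, $\tau\leq C\mu_*^2$. Hence $\mu_*^\tau\to1$ and $u\leq C(\mu_*+|x|)^{-N}$. Put $f(r)=r^N\bar u(r)$ and ${}'=r\partial_r$. The potential $\kappa u^{p-1}$ is $O(|x|^{-2})$. So Harnack's inequality and interior estimates on annuli give, for $|x|=r\leq\rho_0$,
\begin{equation}\label{eq:harn}
r^Nu\simeq f\leq C,\qquad r^{N+1}|\nabla u|+r^{N+2}|\nabla^2u|\leq Cf.
\end{equation}
In particular
\begin{equation}\label{eq:dens}
u^{p+1}+|\nabla u|^2+r^{-2}u^2\leq Cr^{-n}f^2,\qquad|H(r)|+r|T(r)|\leq Cf(r)^2.
\end{equation}
Averaging the equation over spheres, we find
\begin{equation}\label{eq:ode}
f''=(N^2+\eta)f,\qquad|\eta|\leq C(f^{p-1}+r^2).
\end{equation}
Finally, $u^{p+1}\leq C(\mu_*+|x|)^{-n}$ implies
\begin{equation}\label{eq:tauE}
\tau\int_{B_r}u^{p+1}\leq C\mu_*^2\big(1+\log^+(r/\mu_*)\big).
\end{equation}

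The next lemma describes $f$ where it is small.

\begin{lemma}\label{l:neck}
There are $\epsilon_0\in(0,2^{-N})$ and $\rho\in(0,\rho_0)$, independent of $m$, with the following property. Suppose $f\leq\epsilon_0$ on an interval $J\subset(0,\rho]$, and let $s$ be a minimum point of $f$ on $J$. Then, for $r\in J$,
\[
f(r)\simeq f(s)\big[(s/r)^N+(r/s)^N\big].
\]
If $f'(s)=0$, the ratio of the two sides is $\frac12+O(f(r)^{p-1}+r^2+s^2)$.
\end{lemma}

We call a sequence $\mu=\mu_m\to0$ a \emph{scale} with \emph{centre} $b\in\R^n$ if
\[
\mu^Nu(\mu\,\cdot)\to U(\cdot-b)\quad\text{in }C^2_{loc}(\R^n\setminus\{0\}).
\]
By \eqref{eq:hyp} and \cite{cgs}, $\mu_*$ is a scale, and in this case the convergence holds in $C^2_{loc}(\R^n)$.

\begin{lemma}\label{l:scale}
If $r_m\to0$ and $f(r_m)\geq c>0$, then along a subsequence there is a scale $\mu\simeq r_m$.
\end{lemma}

\begin{proof}
Since $f(r)\leq C(r/\mu_*)^N$, we have $r_m\geq c'\mu_*$, and so $r_m^\tau\to1$. By \eqref{eq:harn}, $r_m^Nu(r_m\,\cdot)$ converges to a positive solution of $-\Delta u=Au^{p_0}$ in $\R^n\setminus\{0\}$. By \eqref{eq:H}, \eqref{eq:dens} and \eqref{eq:tauE}, $|H(r_m)|\leq Cr_m^2\to0$. Now apply Lemma \ref{l:cgs}.
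\end{proof}

Let $\mu$ be a scale. Fix $R$ so large that the function $f$ associated with $U(\cdot-b)$ is less than $\epsilon_0$ on $[R,\infty)$. The \emph{exit radius} $r^+$ is the largest number in $(R\mu,\rho]$ such that $f\leq\epsilon_0$ on $[R\mu,r^+]$. Thus $r^+=\rho$ or $f(r^+)=\epsilon_0$. Let $s$ be a minimum point of $f$ on $[R\mu,r^+]$. The convergence to $U(\cdot-b)$ shows that $f(s)\to0$ and $s/\mu\to\infty$. Lemma \ref{l:neck} gives
\begin{equation}\label{eq:neck}
f(r)\simeq(\mu/r)^N\ \text{ on }[R\mu,s],\qquad f(s)^2\simeq f(r^+)\,(\mu/r^+)^N.
\end{equation}
If $s\to0$, then $s<r^+$, and so $f'(s)=0$.

\begin{lemma}\label{l:bal}
Every scale has centre $b=0$ and satisfies
\begin{equation}\label{eq:bal}
\tau+\tfrac14\gamma_nf(s)^2=(\Lambda+o(1))\mu^2.
\end{equation}
If $s\to0$, then also $f(s)=(2+o(1))(\mu/s)^N$.
\end{lemma}

\begin{proof}
We evaluate \eqref{eq:T} and \eqref{eq:H} on $B_s$. By \eqref{eq:dens} and \eqref{eq:neck}, after the substitution $x=\mu y$ the three densities in \eqref{eq:dens} are bounded by $C|y|^{-n}\min\{1,|y|^{2-n}\}$. Since $n\geq5$, this bound is integrable against $|y|$ and $|y|^2$. So dominated convergence applies to all terms except the one containing $N\tau$.

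Write $W=U(\cdot-b)$. From \eqref{eq:T} we get
\[
\frac{T_l(s)}\mu\to\int_{\R^n}\tfrac A{p_0+1}(\Hs y)_lW^{p_0+1}-\tfrac12\partial_lh^{ij}W_iW_j=\beta(\Hs b)_l .
\]
The metric term vanishes because $\partial_lh^{ij}$ is linear and trace-free, while $W$ is radial about $b$.

The term of \eqref{eq:H} containing $N\tau$ equals $\beta N\tau+o(\mu^2)$. Indeed, if $\mu\simeq\mu_*$ then $\int_{B_s}\mathsf ku^{p+1}\to I$ and $\tau=O(\mu^2)$. If $\mu/\mu_*\to\infty$, then both this term and $\tau$ are $o(\mu^2)$, by \eqref{eq:tauE} on $B_{R\mu}$ and \eqref{eq:neck} outside. Hence
\begin{equation}\label{eq:Hs}
H(s)=\beta N\tau+\mu^2\int_{\R^n}\Big(\tfrac A{p_0+1}\Hs(y,y)W^{p_0+1}-h^{ij}W_iW_j\Big)+o(\mu^2)=O(\mu^2).
\end{equation}

Next we compute $H(s)$ from its definition. Suppose $s\to0$. Since $f(s)\to0$, the functions $s^Nu(s\,\cdot)/f(s)$ converge to a positive harmonic function on $\R^n\setminus\{0\}$. Such a function is a combination of $|y|^{2-n}$ and $1$, and $f'(s)=0$ identifies it as $\frac12(|y|^{2-n}+1)$. If instead $s\geq c$, then $f(s)^2$ and $H(s)$ are $O(\mu^{n-2})=o(\mu^2)$. In both cases, by \eqref{eq:Hrad},
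\begin{equation}\label{eq:Hb}
H(s)=-\big(\tfrac12N^2|S^{n-1}|+o(1)\big)f(s)^2+o(\mu^2).
\end{equation}
Comparing with \eqref{eq:Hs} gives $f(s)^2=O(\mu^2)$. So $|T(s)|\leq C\mu^2/s=o(\mu)$, whence $\Hs b=0$ and $b=0$.

For $b=0$ we have $h^{ij}W_iW_j=0$, and the integral in \eqref{eq:Hs} equals $-\beta N\Lambda$. Now \eqref{eq:bal} follows from \eqref{eq:Hs}, \eqref{eq:Hb} and \eqref{eq:const}. For the last assertion, use the second part of Lemma \ref{l:neck} at $r=L\mu$, where $f\to(L+L^{-1})^{-N}$, and let $L\to\infty$.
\end{proof}

\begin{lemma}\label{l:next}
Let $\mu$ be a scale with exit radius $r^+$.
\begin{enumerate}[label=(\alph*)]
\item If $r^+\to0$, then $n\geq7$, and there is a scale $\mu'\simeq r^+$ with
\[
\tau+\gamma_n(\mu/\mu')^N=(\Lambda+o(1))\mu^2.
\]
\item If $n\geq7$ and $\mu/\mu_*\to\infty$, then $r^+\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Here $f(r^+)=\epsilon_0$. By \eqref{eq:neck} and \eqref{eq:bal}, $\mu^{N-2}\leq C(r^+)^N\to0$, so $N>2$. Lemma \ref{l:scale} gives $\mu'$, which has centre $0$ by Lemma \ref{l:bal}. Using Lemma \ref{l:neck} at $r=\mu'/L$ and letting $L\to\infty$, we get $f(s)=(2+o(1))(s/\mu')^N$. Thus $f(s)^2=(4+o(1))(\mu/\mu')^N$, and \eqref{eq:bal} gives the claim.

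(b) Here $\tau=o(\mu^2)$, so $f(s)^2\simeq\mu^2$ by \eqref{eq:bal}. Then \eqref{eq:neck} gives $(r^+)^N\leq C\mu^{N-2}\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:local}]
Let $r^+$ and $s$ be the radii attached to the scale $\mu_*$.

\smallskip
\noindent\emph{Case 1: $r^+\geq c>0$.} By Harnack's inequality $f(r^+)\simeq\ell_m$. Lemma \ref{l:neck} then gives
\[
f(r)\simeq(\mu_*/r)^N+\ell_mr^N\quad\text{on }[R\mu_*,\rho].
\]
With \eqref{eq:harn} and the convergence on $B_{R\mu_*}$, this is the pointwise estimate in (i). So $u_\infty$ is bounded near $0$, and its singularity is removable. By \eqref{eq:dens}, the squared $W^{1,2}$-norm of $u$ on $\{L\mu_*<|x|<1/L\}$ is $O(L^{-2N})$. Inside this annulus the rescaled functions converge to $U$ in $C^1$, and outside it $u\to u_\infty$ in $C^1$. Letting $L\to\infty$ gives the $W^{1,2}$ statement.

Put $e_m=f(s)^2/(4\mu_*^N)$. Then \eqref{eq:single} is \eqref{eq:bal}, and $e_m\simeq\ell_m$ by \eqref{eq:neck}. If $\ell_m\to0$, then $e_m\to0=u_\infty(0)$. If $\ell_m\simeq1$, then $s\simeq\mu_*^{1/2}\to0$. Using Lemma \ref{l:neck} at a fixed $r$ and then letting $r\to0$, we get $f(s)=(2+o(1))s^Nu_\infty(0)$. Together with $f(s)=(2+o(1))(\mu_*/s)^N$, this gives $e_m\to u_\infty(0)$.

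\smallskip
\noindent\emph{Case 2: $r^+\to0$.} By Lemma \ref{l:next}(a), $n\geq7$. Let $f_\infty=r^N\bar u_\infty$. We claim that $f_\infty\geq\epsilon_0$ at arbitrarily small radii.

Otherwise $f_\infty<\epsilon_0$ on some interval $(0,r_0]$ with $r_0\leq\rho$. Let $r_m$ be the largest radius in $(0,r_0]$ with $f(r_m)=\epsilon_0$. Then $r_m\to0$ and $r_m\geq r^+$, so $r_m/\mu_*\to\infty$. By Lemma \ref{l:scale} there is a scale $\mu\simeq r_m$. Its exit radius is much larger than $r_m$, and it tends to zero by Lemma \ref{l:next}(b). Since $f=\epsilon_0$ there, this contradicts the choice of $r_m$. The claim follows, and in particular $u_\infty>0$.

Now take any $r_j\to0$ with $f_\infty(r_j)\geq\epsilon_0/2$. Choose $m_j\to\infty$ so fast that
\[
\mu_{*,m_j}\leq r_j/j,\qquad|u_{m_j}/u_\infty-1|\leq1/j\ \text{ on }\{r_j/j\leq|x|\leq\rho\}.
\]
Apply Lemmas \ref{l:scale} and \ref{l:bal} to $(u_{m_j})$. Along a subsequence, $u_\infty$ dilated by factors comparable to $r_j$ converges to $U$. This holds for every such sequence $(r_j)$. Hence, near $0$, the set $\{f_\infty>\epsilon_0\}$ consists of infinitely many intervals, each containing exactly one critical point $\nu_j$ of $f_\infty$. Moreover $\nu_j^Nu_\infty(\nu_j\,\cdot)\to U$ and $\nu_{j+1}/\nu_j\to0$.

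Lemma \ref{l:neck} applies to $f_\infty$ as well, and gives $f_\infty\simeq(\nu_{j+1}/r)^N+(r/\nu_j)^N$ on $[\nu_{j+1},\nu_j]$. Thus $u_\infty\simeq\sum_jU_{\nu_j}$. Finally, form the diagonal sequence for $r_j=\nu_{j+1}$. For it, $\mu=\nu_{j+1}$ is a scale with $\tau=o(\mu^2)$, and the next scale is $\mu'=(1+o(1))\nu_j$. Lemma \ref{l:next}(a) gives the last formula in (ii).
\end{proof}

\section{The classification}\label{s:class}

\begin{proof}[Proof of Theorem \ref{t:main}]
Since $K$ is Morse and satisfies \eqref{eq:nd}, Theorem \ref{t:bound} gives
\[
\big(\tau+d(\cdot,\Cm)^2\big)u^{p-1}\leq C.
\]
So along a subsequence $u_m\to u_\infty$ in $C^2_{loc}(M\setminus\Cm)$, and the limit is either zero or positive there. We may assume that near each point of $\Cm$ the supremum of $u_m$ either stays bounded or tends to infinity. At a point $x_0$ of the second kind, the function
\[
\tilde u=\Big(\frac{K(x_0)}{4n(n-1)}\Big)^{\frac1{p-1}}\frac u{u_{x_0}}
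\]
satisfies \eqref{eq:hyp}, with $g=g_{x_0}$, $\kappa_m=Ku_{x_0}^{-\tau}/K(x_0)$ and $\Lambda=\Lambda(x_0)$. So Proposition \ref{p:local} applies.

Suppose (ii) holds at some point. This gives the description of $u_\infty$ in (B). Since $\int u_\infty^{p_0+1}=\infty$, the energy diverges by Fatou's lemma. The Green's function of $L_{g_0}$ is bounded below, so $\min u_m\geq c\int u_m^p\geq c'>0$.

For the index, note that $\int(|\nabla U|^2-VU^2)<0$. By density there is $\phi\in C^\infty_c(\R^n\setminus\{0\})$ with $\int(|\nabla\phi|^2-V\phi^2)<0$. For large $j$, the functions $u_{x_0}\phi(\cdot/\nu_j)$ have disjoint supports and are negative directions for $u_\infty$. Any finite number of them are negative directions for $u_m$ when $m$ is large. So the Morse index diverges, and (B) holds.

Suppose now that (i) holds at all blow-up points $x_1,\dots,x_q$, and let $\mu_j$ be the corresponding values of $\mu_*$. Then $u_\infty$ is smooth on $M$, and the $W^{1,2}$ statement in (A) holds. Let $\ell$ be the maximum of $u$ outside the balls $B_\rho(x_j)$. By Harnack's inequality $u\simeq\ell$ there, so
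\begin{equation}\label{eq:glob}
u\simeq\ell+\sum_j\delta_{x_j,\mu_j}\quad\text{on }M.
\end{equation}
For $n\geq6$, \eqref{eq:rate} follows from \eqref{eq:single}. Here we use that, for $n=6$, $\gamma_6=30$ and $\tilde u_\infty(0)=K(x_j)u_\infty(x_j)/120$.

If $u_\infty>0$, then $\ell\simeq1$ and \eqref{eq:glob} is the pointwise estimate in (A). For $n=5$ we then have $q=0$, since \eqref{eq:single} would give $\mu_j^{3/2}\leq C\mu_j^2$.

If $u_\infty\equiv0$, then $\ell\to0$. Testing \eqref{eq:sub} with the first eigenfunction of $L_{g_0}$ and using \eqref{eq:glob}, we get
\[
\ell\leq C\int u\leq C\int u^p\leq C\Big(\ell^p+\sum_j\mu_j^N\Big).
\]
So $\ell\leq C\sum_j\mu_j^N$, and the pointwise estimate again follows from \eqref{eq:glob}. It remains to prove \eqref{eq:rate} for $n=5$. Let $\mu_1$ be the largest of the $\mu_j$. Then $e_m=O(\mu_1^N)$ at every blow-up point, and \eqref{eq:single} at $x_1$ gives $\tau\simeq\mu_1^2$. Since $\tau\leq C\mu_j^2$, all the $\mu_j$ are comparable. Thus $e_m\mu_j^N=O(\mu_j^{3})=o(\mu_j^2)$ for each $j$, and \eqref{eq:rate} follows.
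\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
Each of (i)--(iv) excludes (B) for every subsequence, and the energy is bounded in case (A). If $\tau_m=0$ and $n\neq6$, then \eqref{eq:rate} forces $q=0$.
\end{proof}

\section{Towers on the sphere}\label{s:ex}

We prove Theorem \ref{t:ex} by deforming $K$ to a rotationally symmetric function. For that function a shooting argument produces the solutions, in the spirit of \cite{cl3}. Proposition \ref{p:local} provides the compactness needed during the deformation.

Let $n\geq7$. For $z\in[0,1]$ put $\kappa_z=1+\varepsilon(\xi_{n+1}^2+z\sum_ia_i\xi_i^2)$. Up to a constant factor in $u$, equation \eqref{eq:sub} is the case $z=1$ of
\begin{equation}\label{eq:z}
Pu=A\kappa_zu^p\quad\text{on }S^n,\qquad P=-\Delta+\tfrac{n(n-2)}4.
\end{equation}
Write $\xi=(\theta/\cosh t,\tanh t)$ with $(t,\theta)\in\R\times S^{n-1}$, and let $w=(\cosh t)^{-N}u$. For $\tau=0$ the equation becomes
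\[
-w_{tt}-\Delta_\theta w+N^2w=A\kappa_zw^{p_0}.
\]
Equivalently, $|x|^{-N}w$ solves the flat equation in the variable $x=e^t\theta$. We call a function \emph{symmetric} if it is even in $t$ and in $\theta$. A bar denotes the mean over $\theta$. Define $w_c<2^{-N}<w^*$ by
\[
w_c^{p_0-1}=\tfrac{n-2}{4n},\qquad(w^*)^{p_0-1}=\tfrac{n+1}{4n}.
\]
We always take $\varepsilon<\frac1{n+1}$.

The south pole is a non-degenerate maximum of $\kappa_z$, uniformly in $z$. Consider solutions with $\tau=0$ on the southern hemisphere such that $w$ is uniformly bounded and $\sup u\to\infty$. Then Proposition \ref{p:local} applies to $(1+\varepsilon)^{\frac1{p_0-1}}|x|^{-N}w$. Its alternative (i) is excluded by \eqref{eq:single}, because $\tau=0$ and $N>2$. So (ii) holds, and the heights of the bubbles tend to $(1+\varepsilon)^{-\frac1{p_0-1}}2^{-N}>w_c$. Therefore
\begin{equation}\label{eq:osc}
\text{the energy and the number of $t<0$ with $\bar w(t)=w_c$ both tend to infinity.}
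\end{equation}

\begin{lemma}\label{l:gap}
Let $\varepsilon\leq\varepsilon_0(n)$, and let $u$ be a symmetric positive solution of \eqref{eq:z} with $\tau=0$ and $\max w\leq w^*$. Then $\max w<w^*$, and $\bar w'(t)\neq0$ whenever $\bar w(t)=w_c$.
\end{lemma}

\begin{proof}
Since $\int_\R\sup_\theta|\partial_t\kappa_z|\,dt\leq C\varepsilon$, identity \eqref{eq:H} gives $|H|\leq C\varepsilon$. Suppose the lemma fails for a sequence $\varepsilon\to0$, and translate in $t$ so that the failure occurs at $t=0$. The translates converge to a positive solution with $\kappa=1$ and $H=0$. By Lemma \ref{l:cgs} and evenness in $\theta$, the limit is $(2\cosh(t-t_0))^{-N}$. This function has maximum $2^{-N}<w^*$ and crosses $w_c$ transversally, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ex}]
\emph{Step 1. A fixed point problem.} Let $X$ be the space of continuous symmetric functions $\psi$ on $S^n$ with $\bar\psi=0$. For $(\alpha,\psi)\in(0,\infty)\times X$, let $\phi$ be the radial solution on the southern hemisphere of the initial value problem
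\[
P\phi=\bar F,\qquad F=A\kappa_z(\phi+\psi)_+^p,\qquad\phi(\text{south pole})=\alpha.
\]
Since $\bar F\geq0$, $\phi$ lies below the radial solution of $P\phi=0$ with the same initial value. So $F$ is bounded, and $\phi$ exists up to the equator. It depends continuously in $C^1$ on $(\alpha,\psi,z,\tau)$.

Let $D$ be the $t$-derivative of $\phi$ at the equator. Extend $\phi$ evenly, and put
\[
u=\phi+\psi,\qquad\Psi=P^{-1}(F-\bar F)\in X,\qquad\Phi_{z,\tau}(\alpha,\psi)=(D,\psi-\Psi).
\]
The map $\Phi_{z,\tau}$ is a compact perturbation of the identity. By the maximum principle, its zeros correspond exactly to the symmetric positive solutions of \eqref{eq:z}.

\smallskip
\noindent\emph{Step 2. Compact sets of zeros.} Let $\Sigma$ be the set of $(z,\alpha,\psi)$ with $\Phi_{z,0}(\alpha,\psi)=0$ and $\max w\leq w^*$. Let $\Sigma_j\subset\Sigma$ be the subset on which $\bar w=w_c$ at exactly $j$ values $t<0$. By Lemma \ref{l:gap}, each $\Sigma_j$ is open and closed in the zero set.

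By \eqref{eq:osc}, $u$ is uniformly bounded on $\Sigma_j$. Also $\max u\geq c>0$, as one sees from \eqref{eq:z} at a maximum point. So $\Sigma_j$ is compact, by elliptic estimates and Harnack's inequality. Consequently the Leray--Schauder degree $d_j$ of $\Phi_{z,0}$ on a small neighbourhood of the slice $\Sigma_j(z)$ does not depend on $z$.

\smallskip
\noindent\emph{Step 3. Reduction to one variable.} Let $z=\tau=0$. Suppose that $\psi=\varsigma\Psi$ for some $\varsigma\in[0,1]$, and that $\max w\leq w^*$. The function $\omega=w-\bar w$ is even in $\theta$ and has zero mean, so $\int|\nabla_\theta\omega|^2\geq2n\int\omega^2$. Since $\kappa_0$ depends only on $t$, testing with $\psi$ gives
\[
\frac{(n+2)^2}4\int\omega^2\leq\int|\nabla\omega|^2+N^2\omega^2
=\varsigma A\int\kappa_0\,(w_+^{p_0}-\bar w_+^{p_0})\,\omega
\leq(1+\varepsilon)\frac{(n+1)(n+2)}4\int\omega^2 .
\]
Hence $\psi=0$, and then $\Psi=0$ as well. So the homotopy $(D,\psi-\varsigma\Psi)$ has the same zeros near $\Sigma_j(0)$ for all $\varsigma$. It follows that $d_j$ is the degree of $\alpha\mapsto D(\alpha,0)$ near $\Sigma_j(0)$.

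\smallskip
\noindent\emph{Step 4. Shooting.} For $\psi=0$, the function $w=w_\alpha$ solves $w''=N^2w-A\kappa_0w_+^{p_0}$ on $(-\infty,0]$. On this interval $\kappa_0$ is decreasing, so $H<0$ by \eqref{eq:H}. Then \eqref{eq:Hrad} gives $0<w<2^{-N}$, and \eqref{eq:H} gives $H\geq-C\varepsilon$. At $(w,w')=(w_c,0)$ the bracket in \eqref{eq:Hrad} equals $-\frac1nN^2w_c^2+O(\varepsilon)$. So, for $\varepsilon_0$ small, the trajectory avoids this point, and we can write
\[
(w_c-w,\,w')=\varrho\,(\cos\vartheta,\sin\vartheta),\qquad\varrho>0,\quad\vartheta(-\infty)=0.
\]
The angle $\Theta(\alpha)=\vartheta(0)$ is continuous in $\alpha$ and tends to $0$ as $\alpha\to0$. Whenever $w=w_c$ we have $\vartheta'=1$. Thus the number of $t<0$ with $w(t)=w_c$ is the number of points of $\frac\pi2+\pi\mathbb Z$ in $(0,\Theta)$. By \eqref{eq:osc}, $\Theta(\alpha)\to\infty$ as $\alpha\to\infty$.

Since $D(\alpha,0)=\varrho(0)\sin\Theta(\alpha)$, for $j\geq1$ we have $\Sigma_j(0)=\{\Theta=j\pi\}\times\{0\}$. Near this set, $D$ has the sign of $(-1)^j(\Theta-j\pi)$. The function $\Theta-j\pi$ has degree $1$ on a large interval, so $d_j=(-1)^j\neq0$.

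\smallskip
\noindent\emph{Step 5. Conclusion.} Each $\Sigma_j(1)$ is non-empty. A sequence $u_j\in\Sigma_j(1)$ has no bounded subsequence, because such a subsequence would accumulate in $\Sigma$, where the number of crossings is locally constant. By \eqref{eq:osc}, the least energy on $\Sigma_j(1)$ tends to infinity with $j$.

Given $E$, choose $j$ and a small isolating neighbourhood of $\Sigma_j(1)$ on which the energy exceeds $E$ for all small $\tau$. The degree of $\Phi_{1,\tau}$ on this neighbourhood is still $d_j\neq0$ for small $\tau\geq0$. This gives the required solutions.
\end{proof}

\section{Appendix}

\subsection{The linearized equation}

\begin{proof}[Proof of Lemma \ref{l:ker}]
Let $\phi(r)$ be the component of $\psi$ along a spherical harmonic of degree $k$, with eigenvalue $\lambda_k$. It is a solution, regular at $0$, of
\[
\phi''+\tfrac{n-1}r\phi'+(V-\lambda_kr^{-2})\phi=0,
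\]
where primes now denote $d/dr$. Such solutions form a line. For $k=0,1$ the conditions at the origin therefore give $\phi=0$.

Let $k\geq2$ and $\phi\neq0$, say $\phi>0$ near $0$. The function $\zeta=-U'>0$ solves the equation for $k=1$, so
\[
\big(r^{n-1}\zeta^2(\phi/\zeta)'\big)'=(\lambda_k-\lambda_1)r^{n-3}\phi\zeta .
\]
Hence $\phi$ stays positive, and $r^{n-1}\zeta^2(\phi/\zeta)'\geq c>0$ for $r\geq1$. Since $\zeta\simeq r^{1-n}$ there, $\phi\geq c'r$ for large $r$. This contradicts $\int\y^{-n-1}|\psi|<\infty$.
\end{proof}

\subsection{Projected bubbles}

\begin{proof}[Proof of Lemma \ref{l:proj}]
The kernel of $\G$ is symmetric and comparable to $d_{\hat g}^{\,2-n}$, and $\hat g$-balls of radius $r$ have volume at most $Cr^n$. Splitting the integral in the usual way gives
\begin{equation}\label{eq:conv}
\G(\y^{-k})\leq C\y^{2-\min\{k,n\}}\qquad\text{for }k>2,\ k\neq n.
\end{equation}
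Taking $k=n+1$ and using the symmetry of $\G$ proves (i).

On radial functions, $P_{\hat g}+\Delta_{\R^n}$ equals $-(\partial_r\log\sqrt{\det\hat g})\,\partial_r+c_n^{-1}R_{\hat g}$. So \eqref{eq:metric} gives
\[
|AU^{p_0}-P_{\hat g}(\chi U)|+|VZ_0-P_{\hat g}(\chi Z_0)|\leq C\mu^3\y^{3-n}\leq C\mu^{5/2}\y^{\frac52-n}.
\]
This also covers the region $\mu|y|\geq\rho_0$, where every term is $O(\mu^n)$. Apply \eqref{eq:conv} with $k=n-\frac52>2$, and note that $1-\chi\leq C(\mu\y)^{5/2}$. This proves the first estimate in (ii). Similarly $|VZ_i-P_{\hat g}Z_i|\leq C\mu^2\y^{1-n}$, which gives $|\hat Z_i-Z_i|\leq C\mu^2\y U\leq C\mu U$.

For (iii), note that $Z_0\leq-\frac35NU$ when $|y|\geq2$. By (ii) there is a fixed $\delta>0$ such that $\hat Z_0\leq-\frac N2U$ and $\hat U\leq2U$ on $\{2\leq|y|\leq\delta/\mu\}$. So $\hat Z_0+\frac N4\hat U\leq0$ on this set. On $\{|y|\geq\delta/\mu\}$ we have
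\[
P_{\hat g}\big(\hat Z_0+\tfrac N4\hat U\big)=AU^{p_0-1}\big(p_0Z_0+\tfrac N4U\big)\leq0.
\]
Since $P_{\hat g}$ is coercive, the maximum principle gives $\hat Z_0\leq-\frac N4\hat U$ there too. Finally, the lower bound on the kernel gives $\hat U\geq cU$.
\end{proof}

\subsection{Necks}

\begin{proof}[Proof of Lemma \ref{l:neck}]
Choose $\epsilon_0$ and $\rho$ so small that $|\eta|\leq1$ in \eqref{eq:ode}. Since $N^2\geq\frac94$, we have $f''\geq f$ on $J$. On either side of $s$ use the variable $t=|\log(r/s)|$, so that $0\leq f'(0)\leq Cf(0)$. Then $f(t)\geq f(t')\cosh(t-t')$ for $0\leq t'\leq t$. Therefore
\[
\int_0^t|\eta|\leq C\big(f(t)^{p-1}+r^2+s^2\big).
\]
Let $\phi(t)=f(0)\cosh Nt+N^{-1}f'(0)\sinh Nt$. Then
\[
f(t)=\phi(t)+\frac1N\int_0^t\sinh\big(N(t-t')\big)\,\eta(t')f(t')\,dt',\qquad\sinh\big(N(t-t')\big)\phi(t')\leq\phi(t).
\]
Gronwall's inequality gives $|f/\phi-1|\leq\exp\big(\frac1N\int_0^t|\eta|\big)-1$. This is at most $\frac12$ after decreasing $\epsilon_0$ and $\rho$. Both assertions follow, because $\phi\simeq f(0)\cosh Nt$, with equality when $f'(0)=0$.
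\end{proof}

\end{document}
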